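\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\allowdisplaybreaks

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Mp}{\operatorname{Mp}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\den}{\operatorname{den}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\ #3&#4\end{smallmatrix}\right)}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
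\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\title{On modular forms with Hecke-type expansions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all modular forms that can be written as Hecke-type sums, that is, as theta series over polyhedra for quadratic forms with at most one positive eigenvalue. We allow any number of variables and arbitrary polynomial weights. Apart from an explicit space of Eisenstein series, only unary theta functions and Hecke's theta functions of real quadratic fields occur. In particular, no non-zero cusp form of weight at least $2$ has such an expansion, even approximately.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Hecke \cite{He1} discovered that an indefinite binary quadratic form gives rise to holomorphic modular forms of weight one, provided that the summation in its theta series is confined to a suitable sector. The best known instance, which goes back to Rogers \cite{Ro}, is
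\begin{equation}\label{E:Rogers}
(q;q)_\infty^2=\sum_{\substack{n,j\in\Z\\ n\geq 2|j|}}(-1)^{n+j}q^{\frac{n^2-3j^2}{2}+\frac{n+j}{2}},
\end{equation}
where $(q;q)_\infty:=\prod_{n\geq1}(1-q^n)$ and $q:=e^{2\pi i\tau}$. Such expansions reappeared in the work of Kac and Peterson on affine Lie algebras \cite{KP}, and Andrews then brought them within the reach of $q$-series methods \cite{A1,A2}. They underlie Hickerson's proof of the mock theta conjectures \cite{Hi}, as well as Zwegers' theory of indefinite theta functions \cite{Zw1}.

There are also examples in more variables. In \cite{A3}, Andrews deduced Gauss' theorem on sums of three triangular numbers from the identity
\begin{equation}\label{E:Andrews}
\left(\sum_{n\geq0}q^{\frac{n(n+1)}{2}}\right)^3=\sum_{n\geq0}\sum_{j=0}^{2n}\frac{1+q^{2n+1}}{1-q^{2n+1}}\,q^{2n^2+2n-\frac{j(j+1)}{2}}.
\end{equation}
Once the denominator is expanded, the right-hand side is a triple sum for a quadratic form of signature $(1,2)$. Triple sums of the same signature represent two of the fifth order mock theta functions \cite{Zw2} and occur in Gromov--Witten theory \cite{BRZ}.

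In all of these sums the quadratic form has a single positive eigenvalue, and we take this as the defining property. By a \emph{quasi-polynomial} on $\Z^d$ we mean a polynomial whose coefficients are periodic complex-valued functions.

\begin{definition}
A \emph{Hecke-type sum} is a series
\begin{equation}\label{E:Hecketype}
\sum_{n\in\N_0^d}P(n)q^{E(n)}\qquad(d\in\N_0).
\end{equation}
Here $P$ is a quasi-polynomial, and $E$ is a rational polynomial of degree at most $2$ which tends to infinity on $\N_0^d$ and whose quadratic part has at most one positive eigenvalue. A $q$-series is \emph{of Hecke type} if it is a finite linear combination of Hecke-type sums with coefficients in $\cR:=\bigcup_{N\geq1}\C(q^{1/N})$.
\end{definition}

Sums over the lattice points of other rational polyhedra, such as \eqref{E:Rogers} and \eqref{E:Andrews}, reduce to \eqref{E:Hecketype} by triangulation. Lambert series and partial theta functions are also included.

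The modular completions of sums over cones have been constructed in great generality \cite{ABMP,FK,Na,WR,Zw1}. This leaves the converse question raised by \eqref{E:Rogers} and \eqref{E:Andrews}: which modular forms have an expansion of Hecke type? The closest result that we know is due to Polishchuk \cite{Po}. He considered double sums with periodic coefficients whose sums along all horizontal and vertical lines vanish, and proved that they span the same space as Hecke's theta functions. To our knowledge, the question has been open even for triple sums. One difficulty is that sums in different numbers of variables may cancel one another. Another is that \eqref{E:Hecketype} includes false theta functions, which are not mock modular.

We answer the question for all weights and levels. For $k\in\frac12+\N$, we let $\cH_k$ be Cohen's Eisenstein series \cite{Co}; thus $\cH_{3/2}$ is the generating function of the Hurwitz class numbers. The other functions in the following theorem are recalled in Section \ref{S:Prelim}.

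\begin{theorem}\label{T:main}
A modular form of weight $k\in\frac12\N$ on a congruence subgroup is of Hecke type if and only if it is a linear combination of the following functions:
\begin{enumerate}
\item unary theta functions of weight $k$, if $k\in\{\frac12,\frac32\}$;
\item Hecke's theta functions of real quadratic fields, if $k=1$;
\item Eisenstein series of weight $k$, if $k\in\N$;
\item the series $\cH_k(a\tau+b)$ with $a\in\Q_{>0}$ and $b\in\Q$, if $k\in\frac12+\N$.
\end{enumerate}
\end{theorem}

The remaining modular forms cannot even be approximated. We write $c_\cA(m)$ for the coefficient of $q^m$ in a series $\cA$.

\begin{theorem}\label{T:approx}
Suppose that a modular form $f$ as in Theorem \ref{T:main} is not of Hecke type. Then, for every series $\cA$ of Hecke type, we have
\[
\liminf_{M\to\infty}\frac1{M^{k}}\sum_{m\leq M}\left|c_f(m)-c_\cA(m)\right|^2>0.
\]
\end{theorem}

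For a cusp form, $M^k$ is the order of magnitude of $\sum_{m\leq M}|c_f(m)|^2$ itself. We record three classical special cases of Theorem \ref{T:main}.

\begin{corollary}\label{C:examples}
Let $r\in\N$.
\begin{enumerate}
\item The product $(q;q)_\infty^r$ is of Hecke type if and only if $r\leq3$.
\item The generating function for sums of $r$ squares is of Hecke type if and only if $r\leq8$.
\item The theta function of Ramanujan's form $x^2+y^2+10z^2$ is not of Hecke type.
\end{enumerate}
\end{corollary}

\begin{remark}
The condition on the signature cannot be relaxed. Indeed, the discriminant function is a multiple of $E_{12}-E_6^2$, and so it has an expansion in which the quadratic forms have at most two positive eigenvalues. On the other hand, additional variables and rational coefficient functions never help. Theorem \ref{T:structure} below shows that a modular form of Hecke type has an expansion with constant coefficients in at most $2k$ variables.
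\end{remark}

Our proof does not use modular completions. We regard a sum over a cone as a theta function for a discontinuous vector in the Weil representation and study it along long horocycles. This point of view comes from the work of Marklof \cite{Ma} and Cellarosi and Marklof \cite{CM} on Weyl sums. We then smooth the vector across the faces of the cone, in the spirit of Zwegers' error functions. This lets us remove all sums of weight larger than $k$. The sums of weight $k$ lead to solutions of the wave equation supported in the light cone, and these exist only in very low weight.

We proceed as follows. Section \ref{S:Prelim} collects facts about modular forms, Gauss sums, theta functions, and exponential sums. In Section \ref{S:cone} we pass to homogeneous sums over cones and show that the functions listed in Theorem \ref{T:main} are of Hecke type. Section \ref{S:horo} contains the analysis along horocycles, which we apply in Section \ref{S:proof} to prove the results above.

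\section{Preliminaries}\label{S:Prelim}

We write $\tau=u+iv$, $e(t):=e^{2\pi it}$, and $\N:=\{1,2,\dots\}$. The letter $\phi$ always denotes a periodic function on $\Z^d$. The letter $Q$ denotes a rational quadratic form, with bilinear form $B(x,y):=Q(x+y)-Q(x)-Q(y)$. Unless it is quantified, $A$ is a sufficiently large constant which may change from line to line.

\subsection{Modular forms}
All modular forms are holomorphic, including at the cusps, and belong to congruence subgroups. In half-integral weight we use the theta multiplier.

The \emph{unary theta functions} of weight $k\in\{\frac12,\frac32\}$ are the series $\sum_{n\in\Z}\phi(n)n^{k-\frac12}q^{an^2}$ with $a\in\Q_{>0}$. Those of weight $\frac32$ are cusp forms. By Serre and Stark \cite{SS}, those of weight $\frac12$ span all modular forms of weight $\frac12$.

Suppose that $Q$ is an indefinite binary form which is anisotropic over $\Q$. Let $\sgn$ take the values $\pm1$ on the two components of $\{Q>0\}$. Pell's equation gives an element $T\neq1$ of the identity component of $\operatorname{SO}(Q)$ which preserves $\Z^2$ and $\phi$. Then \emph{Hecke's theta function}
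\begin{equation}\label{E:Hecketheta}
\sum_{\substack{x\in\langle T\rangle\backslash\Z^2\\ Q(x)>0}}\sgn(x)\phi(x)q^{Q(x)}
\end{equation}
is a cusp form of weight $1$ \cite{He1}.

By \cite{He2}, every modular form of weight $k\in\N$ is the sum of a cusp form and an Eisenstein series, and the latter has the shape
\begin{equation}\label{E:Eis}
c+\sum_{n_1,n_2\geq1}\phi(n_1,n_2)n_1^{k-1}q^{\frac{n_1n_2}{N}}.
\end{equation}

For $k=r+\frac12$ with $r\in\N$, we let $\cH_k(\tau):=\sum_{m\geq0}H(r,m)q^m$, where $H(r,m)$ are Cohen's numbers. If $r\geq2$, then $\cH_k$ is a modular form of weight $k$ on $\Gamma_0(4)$ \cite{Co}. If $r=1$, then Zagier \cite{Za} proved that
\begin{equation}\label{E:Zagier}
\widehat{\cH}(\tau):=\cH_{3/2}(\tau)+\frac{1}{16\pi\sqrt v}\sum_{n\in\Z}q^{-n^2}\int_1^\infty t^{-\frac32}e^{-4\pi n^2vt}dt
\end{equation}
transforms with weight $\frac32$ on $\Gamma_0(4)$. At each cusp it equals a constant plus $O(v^{-1/2})$. Its image under $\xi:=2iv^{3/2}\overline{\frac{\partial}{\partial\overline\tau}}$ is a multiple of $\sum_{n\in\Z}q^{n^2}$.

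\subsection{Gauss sums}
For $t\in\Q$, let $\cG_{Q,\phi}(t)$ be the mean value of the periodic function $\phi(x)e(tQ(x))$ on $\Z^d$, and set $\cG_Q:=\cG_{Q,1}$. The proof of the next lemma is modeled on the theory of the Kirillov model \cite{JL}.

\begin{lemma}\label{L:Gauss}
Let $d\geq3$ be odd, and let $Q$ and $Q'$ be forms in $d$ variables with positive determinants. Suppose that $Q'$ is integral and isotropic over $\Q$. Then $\cG_{Q,\phi}(t)$ is a linear combination of the functions $\cG_{Q'}(at+b)$ with $a\in\Q_{>0}$ and $b\in\Q$.
\end{lemma}

\begin{proof}
Since $d$ is odd, we may multiply $Q$ by a positive rational number so that the determinants agree up to a square. We may also assume that $\phi$ is the indicator function of a residue class. Then $\cG_{Q,\phi}=\prod_p\cG_p$, where
\[
\cG_p(t):=\int_{\Z_p^d}\phi_p(x)e_p(tQ(x))dx\qquad(t\in\Q_p)
\]
and $e_p$ is the standard character of $\Q_p$. Similarly $\cG_{Q'}=\prod_p\cG'_p$. Unimodular forms over $\Z_p$, $p$ odd, are classified by rank and determinant. Hence $\cG_p=\cG'_p$ outside a finite set $S$ of primes.

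Let $p\in S$. For large $|t|_p$, the function $\cG_p(t)$ is a constant multiple of $\gamma_p(tQ)|t|_p^{-d/2}$, where the Weil index $\gamma_p$ is a character of the Witt group \cite{We}. The form $Q\perp-Q'$ has even rank and trivial discriminant. Its Witt class is therefore zero or that of the quaternion norm form, and is unchanged by scaling. Thus $\gamma_p(tQ)/\gamma_p(tQ')$ is constant, and
\[
\cG_p\in\C\,\cG'_p+C_c^\infty(\Q_p).
\]

The primitive vectors contribute
\[
\cG'_p(t)-p^{-d}\cG'_p\left(p^2t\right)=\int_{\Q_p}\sigma(m)e_p(tm)dm
\]
to $\cG'_p$. Here the density $\sigma$ lies in $C_c^\infty(\Q_p)$, because $Q'$ is a submersion away from $0$. Moreover $\sigma(0)>0$, because $Q'$ is isotropic. Translating $t$ multiplies $\sigma$ by characters, and so we obtain every locally constant density supported near $0$. Replacing $t$ by $p^{2j}t$ with $j\in\Z$, we obtain all of $C_c^\infty(\Q_p)$. Hence $\cG_p$ is a linear combination of functions $\cG'_p(p^{2j_p}t+b_p)$.

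Finally, given $j_p$ and $b_p$ for $p\in S$, set $a:=\prod_{p\in S}p^{2j_p}$. Choose $b\in\Q$ which is integral outside $S$ and satisfies $b\equiv ap^{-2j_p}b_p\pmod{\Z_p}$ for $p\in S$. Each $\cG'_p$ is invariant under translation by $\Z_p$ and under multiplication by squares of units. Therefore
\[
\prod_{p\in S}\cG'_p\left(p^{2j_p}t+b_p\right)\prod_{p\notin S}\cG'_p(t)=\cG_{Q'}(at+b),
\]
and the lemma follows.
\end{proof}

If $Q$ is integral and non-degenerate and $d=2k\geq5$, then $\cG_Q(t)\ll\den(t)^{-k}$, where $\den(t)$ is the denominator of $t$. By Lipschitz summation,
\begin{equation}\label{E:singular}
S_Q(\tau):=\sum_{t\in\Q}\frac{\cG_Q(t)}{(-i(\tau-t))^{k}}=\frac{(2\pi)^k}{\Gamma(k)}\sum_{m\geq1}m^{k-1}\mathfrak S_Q(m)q^m,
\end{equation}
where $\mathfrak S_Q(m):=\sum_{t\in\Q/\Z}\cG_Q(t)e(-mt)$ is the singular series. Dominated convergence gives $v^kS_Q(t+iv)\to\cG_Q(t)$ as $v\to0$.

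Cohen's series belongs to the isotropic form
\[
Q_0:=(-1)^r\left(x_0^2-4(x_1y_1+\dots+x_ry_r)\right),
\]
which has positive determinant. Indeed, each hyperbolic plane contributes the factor $\den(4t)^{-1}$ to $\cG_{Q_0}(t)$. For $r\geq2$ this yields
\[
\zeta(r)\mathfrak S_{Q_0}(m)=\sum_{n\geq1}n^{-r}\,\#\left\{x\bmod 4n:x^2\equiv(-1)^rm\bmod{4n}\right\}.
\]
By \cite[\S2]{EZ}, the right-hand side is a non-zero constant times $m^{1-k}H(r,m)$. Thus
\begin{equation}\label{E:Cohen}
\cH_k=H(r,0)+c_kS_{Q_0}\qquad\left(k\geq\tfrac52\right)
\end{equation}
with a constant $c_k\neq0$.

\subsection{Theta functions and horocycles}
Let $G:=\Mp_2(\R)$. We denote by $n_u$, $\overline n_s$, and $a_v$ the one-parameter subgroups lying over $\sm1u01$, $\sm10s1$, and $\sm{\sqrt v}00{1/\sqrt v}$. The height of $g\in G$ is $\hgt(g):=\max_{\gamma\in\SL_2(\Z)}\operatorname{Im}(\gamma gi)\geq\frac{\sqrt3}{2}$.

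Let $\Gamma$ have finite index in $\Mp_2(\Z)$, and let $\langle\cdot,\cdot\rangle$ be the inner product for the invariant probability measure on $\Gamma\backslash G$. We always take $\Gamma$ small enough to fix the finitely many automorphic forms under discussion. We take $N\in\N$ such that $n_N\in\Gamma$ and such that all exponents of $q$, and all values of our quadratic forms on $\Z^d$, lie in $\frac1N\Z$. A smooth function on $\Gamma\backslash G$ is \emph{rapidly decreasing} if it and all of its left-invariant derivatives are $O(\hgt^{-A})$ for every $A$.

For non-degenerate $Q$, we use the self-dual Fourier transform $\widehat F(y):=\int_{\R^d} F(x)e(-B(x,y))dx$. The Weil representation $\omega$ of $G$ on the Schwartz space is determined by
\begin{gather*}
\omega(n_u)F(x)=e(uQ(x))F(x),\qquad \omega(a_v)F(x)=v^{\frac d4}F\left(\sqrt vx\right),\\
\widehat{\omega(\overline n_s)F}(y)=e(-sQ(y))\widehat F(y).
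\end{gather*}
The theta function $\theta_F(g):=\sum_{x\in\Z^d}\phi(x)\omega(g)F(x)$ is invariant under a group $\Gamma$ which depends only on $Q$ and $\phi$ \cite{Sh,We}. Each of its derivatives is bounded by $\hgt(g)^{d/4}$ times a Schwartz seminorm of $F$. We have
\begin{equation}\label{E:thetaNA}
\theta_F(n_ua_v)=v^{\frac d4}\sum_{x\in\Z^d}\phi(x)F\left(\sqrt vx\right)e(uQ(x)).
\end{equation}
For discontinuous $F$, we take \eqref{E:thetaNA} as a definition whenever the sum is finite.

We need the effective equidistribution of horocycles in the following form. It is a standard consequence of exponential mixing; see \cite[Proposition 2.4.8]{KM} and also \cite{Ed}.

\begin{lemma}\label{L:horo}
There are $\kappa_0>0$ and $j_1\in\N$ such that, for $\gamma\in\frac1N\Z$, $0<v<1$, and smooth $\Psi$ on $\Gamma\backslash G$,
\[
\frac1N\int_0^N\Psi(n_ua_v)e(\gamma u)du=\delta_{\gamma=0}\langle\Psi,1\rangle+O_\gamma\left(v^{\kappa_0}\|\Psi\|\right).
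\]
Here $\|\Psi\|$ is the supremum of the derivatives of $\Psi$ of order at most $j_1$.
\end{lemma}

From now on we fix a non-zero function $\rho\geq0$ in $C_c^\infty((\frac12,2))$. For a $q$-series $\cA$ we set
\[
[\cA](u,v):=\sum_mc_\cA(m)\rho(mv)e(mu).
\]
A modular form $f$ of weight $k$ has the usual lift $\widetilde f$ to $\Gamma\backslash G$, which satisfies $\widetilde f(n_ua_v)=v^{k/2}f(\tau)$. Let $\varrho$ be the Schwartz function with $\int_\R\varrho(t)e(ty)dt=\rho(y)e^{2\pi y}$, and set $f_\rho(g):=\int_\R\varrho(t)\widetilde f(gn_t)dt$. This function is smooth, its derivatives are bounded by powers of the height, and
\begin{equation}\label{E:frho}
f_\rho(n_ua_v)=v^{\frac k2}[f](u,v).
\end{equation}

If $f$ and $h$ are cusp forms of weight $k$, then the formula for the matrix coefficient of a lowest weight vector reads $\langle\widetilde f(\,\cdot\,n_t),\widetilde h\rangle=(1-\frac{it}2)^{-k}\langle\widetilde f,\widetilde h\rangle$. Hence
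\begin{equation}\label{E:Petersson}
\langle f_\rho,\widetilde h\rangle=c_\rho\langle\widetilde f,\widetilde h\rangle,\qquad c_\rho:=\frac{(4\pi)^k}{\Gamma(k)}\int_0^\infty\rho(y)e^{-2\pi y}y^{k-1}dy>0.
\end{equation}

\subsection{Exponential sums}
For $0<v\leq\frac19$ we abbreviate
\[
X:=v^{-\frac12},\qquad L:=\log X,\qquad Y:=\hgt(n_ua_v).
\]
For fixed $c\in\Q\setminus\{0\}$ and $Z\geq1$, let $W(u,Z)$ be the supremum of $|\sum_{n\in I}e(cun^2+\beta n)|$ over all $\beta\in\R$ and all intervals $I$ of length at most $Z$.

\begin{lemma}\label{L:Weyl}
The following estimates hold.
\begin{enumerate}
\item We have $\int_0^NW(u,Z)^2du\ll Z\log(2Z)$.
\item For $R\geq1$, we have $W(u,RX)\ll R(XYL)^{1/2}$.
\item Fix $M\in\N$ and $s>2$. Uniformly for $j\geq0$ and for $\Phi$ in a bounded subset of $C_c^\infty(\R\times\R_{>0})$, we have
\[
\sum_{b\in\frac1M\Z}\ \sup_{z_0\in\R}\left|\sum_{z\in z_0+M\Z}\Phi\left(\frac{z}{2^jX},\frac{2^jb}{X}\right)e(uzb)\right|\ll2^{j(1-s)}XY^{\frac s2}.
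\]
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof $\|t\|$ is the distance from $t$ to $\Z$. Weyl differencing gives
\begin{equation}\label{E:differencing}
W(u,Z)^2\ll\sum_{|n|\leq Z}\min\left(Z,\|2cun\|^{-1}\right),
\end{equation}
and integrating yields (1).

Consider the lattice $\Lambda:=\{(n/X,X(un-m)):n,m\in\Z\}$. Its non-zero vectors have squared length $|n\tau-m|^2/v\geq1/Y$. Hence every unit square contains $O(Y)$ points of $\Lambda$, and $\sum_{\lambda\in\Lambda\setminus\{0\}}|\lambda|^{-s}\ll Y^{s/2}$. Take $Z=X$ in \eqref{E:differencing} and clear the denominator of $2c$. The terms are then $\ll X/(1+|\lambda_2|)$ for distinct $\lambda\in\Lambda$ with $\lambda_1\ll1$ and $\lambda_2\ll X$. This proves (2) for $R=1$, and the general case follows by splitting the interval.

In (3), only integers $n=Mb$ with $0<n\ll2^{-j}X$ contribute. By Poisson summation, the inner sum is
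\[
\ll2^jX\left(1+2^jX\|un\|\right)^{-s}\ll2^jX\left(2^j|\lambda|\right)^{-s},
\]
where $\lambda=(n/X,\pm X\|un\|)\in\Lambda$. Summing over $\lambda$ finishes the proof.
\end{proof}

\section{Representation in terms of cone sums}\label{S:cone}

Let $C:=\R_{\geq0}^d$, with interior $C^\circ$ and standard generators $\be_1,\dots,\be_d$. Suppose that $Q$ has signature $(1,d-1)$ and is non-negative on $C$. Then $C\setminus\{0\}$ lies in one component of $\{Q\geq0\}\setminus\{0\}$. Hence $B(\be_i,\be_l)>0$ for $i\neq l$, and
\begin{equation}\label{E:proper}
Q(x)\gg\max_l x_l\cdot\min_l x_l\qquad(x\in C).
\end{equation}
A subspace that contains a vector with $Q>0$ is non-degenerate and again has exactly one positive eigenvalue. This applies to the span of every face of $C$, except for the origin and the isotropic edges.

\begin{definition}
Let $Q$ be as above, and let $P$ be a homogeneous polynomial of degree $\nu$. We call
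\[
\Theta:=\sum_{x\in\N^d}\phi(x)P(x)q^{Q(x)}
\]
a \emph{cone sum of weight} $w:=\frac d2+\nu$.
\end{definition}

By \eqref{E:proper}, every cone sum is a Hecke-type sum. We first prove a converse.

\begin{lemma}\label{L:reduce}
Every series of Hecke type is an $\cR$-linear combination of $1$ and cone sums.
\end{lemma}

\begin{proof}
We treat \eqref{E:Hecketype} by induction on $d$, the case $d=0$ being clear. The symmetric difference of $\N_0^d$ and an integral translate of it is a finite disjoint union of translated coordinate orthants of smaller dimension. So if $E$ also tends to infinity on the translate, then the two sums differ by Hecke-type sums in fewer variables.

Let $Q$ be the quadratic part of $E$, and first suppose that $Q$ is degenerate. Choose $r\in\Z^d\setminus\{0\}$ in its radical such that $r$ is a period of the coefficients of $P$. Then $E(n+r)=E(n)+\gamma$ for a constant $\gamma$. There is a quasi-polynomial $P_1$ over $\cR$ with
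\[
P(n)=P_1(n)-q^\gamma P_1(n+r).
\]
Indeed, on polynomials this difference operator is invertible if $\gamma\neq0$ and surjective if $\gamma=0$. Thus \eqref{E:Hecketype} is the difference of the sums of $P_1q^E$ over $\N_0^d$ and over $r+\N_0^d$, and the induction hypothesis applies.

Now suppose that $Q$ is non-degenerate, so that $E(n)=Q(n+a)+\gamma$ with $a\in\Q^d$. Since $E$ tends to infinity, $Q$ is non-negative on $C$, and hence it has signature $(1,d-1)$. By \eqref{E:proper}, we may replace $\N_0^d$ by its translate $\{n\in\Z^d:n+a\in C^\circ\}$. Substituting $x=M(n+a)$ with $Ma\in\Z^d$, we obtain $q^\gamma$ times a sum of cone sums.
\end{proof}

For $x\in C$ with $Q(x)>0$, the space $x^\perp$ is Euclidean with respect to $-Q$. We let $\alpha(x)$ be the solid angle of $C$ at $x$. This is the proportion of the unit ball of $x^\perp$ on which $y_l\geq0$ for all $l$ with $x_l=0$. These coordinate functions are represented, via $B$, by vectors in $x^\perp$, and $\alpha(x)$ depends only on their Gram matrix. Thus it may be computed in any negative definite subspace containing them, and it is constant on each open face. We have $\alpha=1$ on $C^\circ$, and we set $\alpha:=0$ where it has not been defined. Let
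\[
\Theta^*:=\sum_{x\in\Z^d}\alpha(x)\phi(x)P(x)q^{Q(x)}.
\]
Splitting this sum according to the faces, we see that
\begin{equation}\label{E:faces}
\Theta^*-\Theta\ \text{ is a sum of cone sums of weight less than }w.
\end{equation}

We next compute radial limits in half-integral weight.

\begin{lemma}\label{L:radial}
Let $k\in\frac12+\N$, and let $\Theta$ be a cone sum of weight $w\leq k$. Then there is a constant $c$ such that
\[
\lim_{v\to0}v^k\Theta(t+iv)=c\,\cG_{Q,\phi}(t)\qquad(t\in\Q).
\]
If $d<2k$, then $c=0$. If $d=2k$, then $P$ is constant and $c=P\int_Ce^{-2\pi Q(x)}dx$.
\end{lemma}

\begin{proof}
Consider the terms in which $x_i$ is the largest coordinate. If $Q(\be_i)>0$, then $Q(x)\gg|x|^2$, and these terms contribute $O(v^{-(d+\nu)/2})$. If $Q(\be_i)=0$, then $d\geq2$ and $Q(x)\gg x_is\gg s^2$, where $s:=\sum_{l\neq i}x_l$. In this case the contribution is, for some $c'>0$,
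\begin{equation}\label{E:edge}
\ll\sum_{s\geq1}s^{d-2}(vs)^{-\nu-1}e^{-c'vs^2}\ll v^{-\frac{d+\nu}{2}}+v^{-\nu-1}\log\frac1v.
\end{equation}
Here $\nu+1\leq w\leq k$, and so $\nu+1<k$ because $k\notin\Z$. If $d<2k$, then also $\frac{d+\nu}2<k$, and the limit is $0$.

If $d=2k$, then $\nu=0$. The terms of \eqref{E:edge} with $s\leq\delta X$ contribute $O(\delta^{d-2}v^{-k})$. On the remaining terms $e^{-2\pi vQ(x)}$ decays exponentially in $|x|/X$, so they form a convergent Riemann sum in each residue class. Letting $\delta\to0$ proves the lemma.
\end{proof}

We can now prove one direction of Theorem \ref{T:main}.

\begin{proposition}\label{P:sufficient}
The functions listed in Theorem \ref{T:main} are of Hecke type. So is $S_Q$, for every integral form $Q$ of positive determinant in an odd number $d\geq5$ of variables. Moreover, for $k\in\frac12+\N$ there is a constant $c_k\neq0$ such that
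\begin{equation}\label{E:Hradial}
\lim_{v\to0}v^k\cH_k(t+iv)=c_k\cG_{Q_0}(t)\qquad(t\in\Q).
\end{equation}
\end{proposition}

\begin{proof}
The claim is clear for unary theta functions and for \eqref{E:Eis}. A sum over the lattice points of a relatively open rational simplicial cone in $\{Q>0\}$ becomes a cone sum after a rational change of variables. This covers \eqref{E:Hecketheta}, since $\langle T\rangle$ has a half-open rational sector as fundamental domain in each component. The substitution $\tau\mapsto a\tau+b$ preserves Hecke-type sums, so it remains to consider $\cH_k$ and $S_Q$.

The Hurwitz class numbers count reduced binary forms. Thus, up to a constant and cone sums of smaller weight,
\[
\cH_{3/2}(\tau)=\sum_{|b|<a<c}q^{4ac-b^2}.
\]
This is a cone sum in the variables $a+b$, $a-b$, and $c-a$, and its Gauss sum is $\frac12\cG_{Q_0}$. Lemma \ref{L:radial} gives \eqref{E:Hradial} for $k=\frac32$.

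Let $d=2k\geq5$, so that \eqref{E:Hradial} follows from \eqref{E:Cohen}. Set $Q_1:=x_1^2-x_2^2-\dots-x_d^2$. Choose a torsion-free subgroup $\Delta$ of finite index in $\operatorname{O}(Q_1,\Z)$ which preserves $C^+:=\{Q_1>0,\ x_1>0\}$. The genus of $Q_1$ has one class. Hence Siegel's theorem \cite{Si} states that the number of $\Delta$-orbits of $x\in\Z^d\cap C^+$ with $Q_1(x)=m$ is a positive constant times $m^{k-1}\mathfrak S_{Q_1}(m)$. By \eqref{E:singular}, $S_{Q_1}$ is therefore a multiple of
\[
\sum_{x\in\Delta\backslash(\Z^d\cap C^+)}q^{Q_1(x)}.
\]
By polyhedral reduction theory \cite[Chapter II]{AMRT}, a set of representatives for $\Delta\backslash C^+$ is given by a finite disjoint union of relatively open rational simplicial cones. Thus $S_{Q_1}$ is a sum of cone sums. Lemma \ref{L:Gauss} gives a relation $\cG_Q(t)=\sum_j\lambda_j\cG_{Q_1}(a_jt+b_j)$, and then
\[
S_Q(\tau)=\sum_j\lambda_ja_j^kS_{Q_1}(a_j\tau+b_j)
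\]
is of Hecke type. Taking $Q=Q_0$ and using \eqref{E:Cohen} completes the proof.
\end{proof}

\section{Cone sums along horocycles}\label{S:horo}

Throughout this section we fix a cone sum $\Theta$ of weight $w$, with data $Q$, $\phi$, $P$, and $\nu$. Choose a smooth non-decreasing function $\chi$ which vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Let $\Xi_0$ be the indicator function of $C^\circ$, and let $\Xi_\varepsilon(x):=\prod_l\chi(x_l/\varepsilon)$ for $0<\varepsilon\leq1$. We set
\[
F_\varepsilon:=\Xi_\varepsilon P\rho(Q)\qquad(0\leq\varepsilon\leq1).
\]
If $\varepsilon>0$, then \eqref{E:proper} shows that $F_\varepsilon$ is smooth and supported in $|x|\ll\varepsilon^{-1}$. Hence each of its Schwartz seminorms is $O(\varepsilon^{-A})$. For $\varepsilon=0$ we have
\begin{equation}\label{E:F0}
\theta_{F_0}(n_ua_v)=v^{\frac w2}[\Theta](u,v).
\end{equation}

The support of $F_0$ is unbounded along the isotropic edges of $C$, so we decompose it dyadically there. Suppose that $Q(\be_i)=0$, and choose a rational isotropic vector $\be'$ with $B(\be_i,\be')=1$. Write
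\[
x=z\be_i+b\be'+y,\qquad y\perp\be_i,\be',
\]
so that $Q(x)=zb+Q(y)$. The coordinates $x_l$ with $l\neq i$ are linear functions of $(b,y)$, and conversely. On $C$ we have $|y|\ll b\asymp\sum_{l\neq i}x_l$. Hence, if $j_0$ is large, the conditions $x\in C$, $Q(x)\geq\frac12$, and $b\leq2^{1-j_0}$ force $x_i$ to be large and the other coordinates to be small. The same conclusion holds if we only assume $x_l\geq0$ for $l\neq i$.

Choose $\beta\in C_c^\infty((\frac12,2))$ with $\sum_{j\in\Z}\beta(2^jb)=1$ for $b>0$. Also choose a smooth compactly supported function $\varsigma(y)$ which equals $1$ near $0$. For $j\geq j_0$ we define
\[
\Psi_{i,j}:=P\rho(Q)\beta\left(2^jb\right)\varsigma(y),\qquad T_{i,j}(z,b,y):=\left(2^jz,2^{-j}b,y\right).
\]
Note that $T_{i,j}$ preserves $Q$. If $j_0$ is large, then the restriction of $P\rho(Q)-\sum_{i,j}\Psi_{i,j}$ to $C$ has compact support and extends to a function $\Psi_0\in C_c^\infty(\{Q>0\})$. To this last piece we attach $j:=0$ and $T_0:=1$. Letting $\iota$ run through $0$ and the pairs $(i,j)$, we obtain
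\begin{equation}\label{E:pieces}
P\rho(Q)=\sum_\iota\Psi_\iota\quad\text{on }C,\qquad\Psi_\iota=2^{j\nu}\,\Phi_\iota\circ T_\iota^{-1},
\end{equation}
where the $\Phi_\iota$ form a bounded subset of $C_c^\infty(\{Q>0\})$. In particular, $\Psi_\iota$ is supported in $|x|\ll2^j$, and the $L^1$-norm of its Fourier transform is $O(2^{j\nu})$.

We first show that $\theta_{F_\varepsilon}$ approximates $\theta_{F_0}$ up to logarithms.

\begin{lemma}\label{L:approx}
Uniformly for $\rho$ in a bounded subset of $C_c^\infty((\frac12,2))$, we have
\begin{equation}\label{E:pointwise}
\theta_{F_0}(n_ua_v)\ll Y^AL^A.
\end{equation}
Moreover, there is a $\kappa_1>0$ such that, for all sufficiently small $\varepsilon\geq1/X$,
\begin{equation}\label{E:mean}
\int_0^N\left|\theta_{F_0}(n_ua_v)-\theta_{F_\varepsilon}(n_ua_v)\right|Y^{-A}du\ll\varepsilon^{\kappa_1}L^A.
\end{equation}
\end{lemma}

\begin{proof}
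Each factor of $\Xi_\varepsilon$ is an average of indicator functions of intervals. On the integers $n$ with $|n|\leq X^{O(1)}$, such an indicator function can be written as $\int_0^1\mu(t)e(tn)dt$ with $\int_0^1|\mu|\ll L$. So in \eqref{E:thetaNA} we may replace a factor of $\Xi_\varepsilon$ by an additive character, at the cost of a factor $O(L)$. Also, in any system of rational coordinates, the extension of $\phi$ by zero is a finite linear combination of additive characters of a rectangular lattice.

For the piece $\Psi_0$ we remove all factors of $\Xi_\varepsilon$ in this way and pass to rational coordinates which diagonalize $Q$. We restrict the sum to a box of side $O(X)$ containing its support, and apply Fourier inversion to $\Psi_0$. The sum then factors into $d$ Weyl sums. Lemma \ref{L:Weyl} (2) gives $\theta_{\Xi_\varepsilon\Psi_0}(n_ua_v)\ll Y^{d/2}L^{3d/2}$.

For $\Psi_{i,j}$, the $i$-th factor of $\Xi_\varepsilon$ equals $1$ on the support of the remaining product. The other factors give characters which do not involve $z$. We apply Fourier inversion in $y$ only, and diagonalize $Q(y)$. The sum over $y$ is $O((XYL)^{(d-2)/2})$ by Lemma \ref{L:Weyl} (2). For the sum over $z$ and $b$, we split $z$ into residue classes and use Lemma \ref{L:Weyl} (3) with $s=\nu+3$. Thus, for every piece and all $0\leq\varepsilon\leq1$,
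\begin{equation}\label{E:piecebound}
\theta_{\Xi_\varepsilon\Psi_\iota}(n_ua_v)\ll2^{-j}Y^AL^A.
\end{equation}
Summing over $\iota$ proves \eqref{E:pointwise}.

For \eqref{E:mean}, set $R:=\varepsilon^{-1/(4d+4\nu)}$. By \eqref{E:piecebound}, the pieces with $2^j>R$ contribute $O(L^A/R)$. Suppose that $2^j\leq R$. Telescoping writes $\Xi_0-\Xi_\varepsilon$ as a sum of $d$ products. In the $l$-th product, the $l$-th factor is an average of indicator functions of subintervals of $(0,2\varepsilon]$.

If the hyperplane $x_l=0$ is degenerate, then $d=2$ and $Q(x)\ll x_l|x|\ll\varepsilon R$. This product then does not meet the support of $\Psi_\iota$. Otherwise we choose diagonalizing coordinates, the first of which is proportional to $x_l$. We keep the $l$-th factor and argue as for $\Psi_0$. This gives the bound
\[
\ll2^{j\nu}X^{-\frac d2}L^d\,W(u,\varepsilon X)\left(2^j(XYL)^{\frac12}\right)^{d-1}.
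\]
By Lemma \ref{L:Weyl} (1) and the Cauchy--Schwarz inequality, these pieces contribute
\[
O\left(R^{d+\nu}\varepsilon^{\frac12}L^A\right)=O\left(\varepsilon^{\frac14}L^A\right)
\]
in total, and \eqref{E:mean} follows.
\end{proof}

For a $q$-series $\cA$ and a rapidly decreasing function $\psi$, we set
\[
J_v(\cA,\psi):=\frac1N\int_0^N[\cA](u,v)\overline{\psi(n_ua_v)}\,du.
\]

\begin{proposition}\label{P:limit}
Let $\gamma\in\frac1N\Z$, and let $\varepsilon=v^\kappa$ with $\kappa>0$ fixed and sufficiently small. As $v\to0$, we have $v^{w/2}J_v(q^\gamma\Theta,\psi)\ll L^A$ and
\[
v^{\frac w2}J_v(q^\gamma\Theta,\psi)=\delta_{\gamma=0}\langle\theta_{F_\varepsilon},\psi\rangle+o(1).
\]
If $f$ is a modular form of weight $k$, then $v^{k/2}J_v(q^\gamma f,\psi)\to\delta_{\gamma=0}\langle f_\rho,\psi\rangle$.
\end{proposition}

\begin{proof}
Multiplying $\cA$ by $q^\gamma$ multiplies $[\cA]$ by $e(\gamma u)$ and replaces $\rho$ by $\rho(\,\cdot+\gamma v)=\rho+v\rho_v$. For small $v$, the functions $\rho_v$ are bounded in $C_c^\infty((\frac12,2))$. Hence \eqref{E:F0} and \eqref{E:pointwise} give the first bound and show that $v\rho_v$ contributes $o(1)$. By \eqref{E:mean}, we may then replace $\theta_{F_0}$ by $\theta_{F_\varepsilon}$, with error $O(v^{\kappa\kappa_1}L^A)$. Finally we apply Lemma \ref{L:horo} to $\theta_{F_\varepsilon}\overline\psi$. The error is $O(v^{\kappa_0}\varepsilon^{-A})$, which tends to $0$ for small $\kappa$. The claim for $f$ follows in the same way from \eqref{E:frho} and Lemma \ref{L:horo}.
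\end{proof}

We now recover $\Theta^*$ from the functions $\theta_{F_\varepsilon}$. Fix $\varphi\in C_c^\infty(\R)$ with integral $1$, and set $\varphi_1(t):=\int_\R\varphi(s)e(-st)ds$. For $0<\delta\leq1$, let $M_\delta$ be the Fourier multiplier with symbol $\varphi_1(\delta Q(y))$. On Schwartz functions we have
\[
M_\delta=\int_\R\varphi(s)\omega(\overline n_{\delta s})ds,
\]
and $M_\delta$ commutes with the isometries $T_\iota$.

\begin{lemma}\label{L:multiplier}
The functions $M_\delta(\Xi_\varepsilon\Psi_\iota)$ are continuous for $0\leq\varepsilon\leq1$, and they have the following properties.
\begin{enumerate}
\item For fixed $\delta$ and $\iota$, we have $M_\delta(\Xi_\varepsilon\Psi_\iota)\to M_\delta(\Xi_0\Psi_\iota)$ uniformly as $\varepsilon\to0$.
\item There is an $R_0$ such that, for every $A$ and uniformly in $\delta$, $\varepsilon$, and $\iota$,
\[
M_\delta(\Xi_\varepsilon\Psi_\iota)(T_\iota x)\ll2^{j\nu}|x|^{-A}\qquad(|x|\geq R_0).
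\]
\item For fixed $\iota$, we have $M_\delta(\Xi_0\Psi_\iota)\to\alpha\Psi_\iota$ pointwise and boundedly as $\delta\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V:=\Phi_\iota\cdot(\Xi_\varepsilon\circ T_\iota)$, and let $\cE:=\sum_lx_l\frac{\partial}{\partial x_l}$ be the Euler operator. The functions $V$ are supported in a fixed compact set $\mathcal K\subset\{Q>0\}$. For each $n$, the functions $\cE^nV$ are uniformly bounded, since $\Xi_0$ is homogeneous and $(t\frac{d}{dt})^n\chi(t)$ is bounded.

A non-zero isotropic vector is never orthogonal to a vector with $Q>0$. By compactness, there is a $c>0$ such that $|B(x,y)|\gg|y|$ whenever $x\in\mathcal K$ and $|Q(y)|\leq2c|y|^2$. Integrating by parts along rays, we find that
\begin{equation}\label{E:wavefront}
\widehat V\text{ and its derivatives decrease rapidly on }\left\{|Q(y)|\leq2c|y|^2\right\},
\end{equation}
uniformly in $V$. For fixed $\delta$, the symbol $\varphi_1(\delta Q)$ decreases rapidly outside this cone. Thus $M_\delta V$ is given by an absolutely convergent Fourier integral, and (1) follows by dominated convergence.

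For (2), choose a smooth function $\sigma$ which is homogeneous of degree $0$ for $|y|\geq2$. We require that $\sigma(y)=1$ if $|y|\leq1$ or $|Q(y)|\leq c|y|^2$, and that $\sigma(y)=0$ if $|y|\geq2$ and $|Q(y)|\geq2c|y|^2$. By \eqref{E:wavefront}, the functions $\sigma\varphi_1(\delta Q)\widehat V$ are bounded in the Schwartz space. The derivatives of order $n$ of $(1-\sigma)\varphi_1(\delta Q)$ are $O((1+|y|)^{-n})$, uniformly in $\delta$. Hence the convolution kernel of this multiplier is uniformly $O(|x|^{-A})$ for $|x|\geq1$. Together these facts give $M_\delta V(x)\ll|x|^{-A}$ at distance at least $1$ from $\mathcal K$, which is (2).

For (3), we use a partition of unity. It suffices to treat $\Psi\in C_c^\infty$ supported near a point $x_0\in C$ with $Q(x_0)>0$. Let $I$ be the set of indices of the vanishing coordinates of $x_0$. We may replace $\Xi_0$ by the indicator function $\Xi$ of $\{x_l>0\text{ for }l\in I\}$. Let $U':=\{x_l=0\text{ for }l\in I\}$. Its orthogonal complement $U''$ is negative definite, since $x_0\in U'$. Write $x=x'+x''$ accordingly, so that $\Xi$ depends only on $x''$.

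Let $\Psi_1(y',x'')$ be the Fourier transform of $\Psi$ in $x'$. Let $K_t$ be the inverse Fourier transform of $\varphi_1(t+Q(y''))$ on $U''$. This is a Schwartz function which depends continuously on $t$, and each of its seminorms is $O((1+|t|)^A)$. We have
\[
M_\delta(\Xi\Psi)(x)=\int_{U'}\int_{U''}e(B(x',y'))\,\Psi_1\left(y',x''-\sqrt\delta z\right)\Xi\left(x''-\sqrt\delta z\right)K_{\delta Q(y')}(z)\,dz\,dy'.
\]
Since $\Psi_1$ decreases rapidly in $y'$, this is uniformly bounded. By dominated convergence, it tends to $0$ if $x_l<0$ for some $l\in I$. Otherwise it tends to $\Psi(x)$ times the integral of $K_0$ over the cone
\[
\left\{z\in U'':z_l<0\text{ for all }l\in I\text{ with }x_l=0\right\}.
\]
Now $K_0$ is radial and has integral $\varphi_1(0)=1$. Hence its integral over a cone is the solid angle of that cone, and the limit is $\alpha(x)\Psi(x)$.
\end{proof}

For $m\in\frac1N\N$ and a continuous function $\Psi$ on $\Gamma\backslash G$, we set
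\[
I_{m,\delta}(\Psi):=\frac1N\int_0^\infty\int_\R\int_0^N\Psi(n_ua_v\overline n_{\delta s})e(-mu)\varphi(s)\rho(mv)\,du\,ds\,dv.
\]
The map $(u,v,s)\mapsto n_ua_v\overline n_s$ is a diffeomorphism onto an open subset of $G$. Therefore $I_{m,\delta}=\langle\,\cdot\,,\psi\rangle$ for some $\psi\in C_c^\infty(\Gamma\backslash G)$. If $f$ is a modular form of weight $k$, then \eqref{E:frho} gives
\begin{equation}\label{E:recoverf}
\lim_{\delta\to0}I_{m,\delta}(f_\rho)=c_f(m)\int_0^\infty v^{\frac k2}\rho(mv)^2dv.
\end{equation}
The analogous formula for cone sums produces the solid angles.

\begin{proposition}\label{P:recover}
We have
\[
\lim_{\delta\to0}\lim_{\varepsilon\to0}I_{m,\delta}(\theta_{F_\varepsilon})=c_{\Theta^*}(m)\int_0^\infty v^{\frac w2}\rho(mv)^2dv.
\]
\end{proposition}

\begin{proof}
By \eqref{E:pieces},
\[
I_{m,\delta}(\theta_{F_\varepsilon})=\int_0^\infty v^{\frac d4}\rho(mv)\sum_\iota\sum_{\substack{x\in\Z^d\\ Q(x)=m}}\phi(x)M_\delta(\Xi_\varepsilon\Psi_\iota)\left(\sqrt vx\right)dv.
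\]
Let $\iota=(i,j)$. Since $Q(x)=m>0$, the coordinate $b$ of $x$ is non-zero, and it has bounded denominator. Hence $|T_\iota^{-1}x|\gg2^j$. We also have $|T_\iota^{-1}x|\gg2^{-j}|x|$, so that
\[
\left|T_\iota^{-1}x\right|^3\gg2^j|x|.
\]
This is trivially true for $\iota=0$ as well. By Lemma \ref{L:multiplier} (2), all but finitely many terms are therefore $O((2^j|x|)^{-A})$ for every $A$. The bound is uniform in $\delta$, $\varepsilon$, and $v\in[\frac1{2m},\frac2m]$. By Lemma \ref{L:multiplier} (1) and (3), we may take both limits termwise. The double sum becomes
\[
\sum_{Q(x)=m}\alpha(x)\phi(x)P\left(\sqrt vx\right)\rho(mv)=v^{\frac\nu2}\rho(mv)c_{\Theta^*}(m),
\]
as required.
\end{proof}

\section{Proof of Theorems \ref{T:main} and \ref{T:approx}}\label{S:proof}

We begin by removing the cone sums whose weight is too large.

\begin{theorem}\label{T:structure}
Let $f$ be a modular form of weight $k$. Suppose that there are a series $\cA$ of Hecke type and a sequence $M_n\to\infty$ such that
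\[
\sum_{m\leq M_n}|c_f(m)-c_\cA(m)|^2=o\left(M_n^k\right).
\]
Then $f-c_f(0)$ is a finite sum of series $\Theta^*$, where each $\Theta$ is a cone sum of weight $k$.
\end{theorem}

\begin{proof}
We apply Lemma \ref{L:reduce} and clear denominators. This gives
\begin{equation}\label{E:representation}
Df=D(f-\cA)+D'+\sum_\gamma q^\gamma\sum_{\Theta\in\mathcal T_\gamma}\Theta.
\end{equation}
Here $D,D'\in\C[q^{\pm1/N}]$, the constant term of $D$ is $1$, $\gamma$ runs through a finite subset of $\frac1N\Z$, and each $\mathcal T_\gamma$ is a finite family of cone sums. Let $w\geq k$ be minimal such that a representation \eqref{E:representation} exists in which all weights are at most $w$. Let $\mathcal T_\gamma^w$ consist of the members of $\mathcal T_\gamma$ of weight $w$.

Fix $\gamma\in\frac1N\Z$ and $\psi\in C_c^\infty(\Gamma\backslash G)$. We multiply \eqref{E:representation} by $q^{-\gamma}$ and apply $v^{w/2}J_v(\,\cdot\,,\psi)$ with $v=3/M_n$. The term $D(f-\cA)$ contributes $o(1)$, by the hypothesis and Parseval's identity. The term $D'$ contributes $0$ for large $n$. By Proposition \ref{P:limit}, the cone sums of weight less than $w$ contribute $o(1)$, and we obtain
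\[
\lim_{n\to\infty}\sum_{\Theta\in\mathcal T_\gamma^w}\left\langle\theta_{F^\Theta_{\varepsilon_n}},\psi\right\rangle=\delta_{w=k}\,c_D(\gamma)\langle f_\rho,\psi\rangle.
\]
Here $F^\Theta_\varepsilon$ is the function attached to $\Theta$ in Section \ref{S:horo}, and $\varepsilon_n\to0$.

We now choose $\psi$ to represent $I_{m,\delta}$ and let $\delta\to0$. By \eqref{E:recoverf} and Proposition \ref{P:recover}, applied for all $m>0$, we find that
\begin{equation}\label{E:top}
\sum_{\Theta\in\mathcal T_\gamma^w}\Theta^*=\delta_{w=k}\,c_D(\gamma)\left(f-c_f(0)\right).
\end{equation}
If $w>k$, then the right-hand side vanishes for every $\gamma$. By \eqref{E:faces}, each $\sum_{\Theta\in\mathcal T_\gamma^w}\Theta$ is then a sum of cone sums of smaller weight. This contradicts the minimality of $w$. Thus $w=k$, and the case $\gamma=0$ of \eqref{E:top} is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:approx}]
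If the lower limit were $0$, then $f$ would be of Hecke type by Theorem \ref{T:structure} and \eqref{E:faces}.
\end{proof}

We next show that theta functions of signature $(1,d-1)$ are orthogonal to nearly all cusp forms. This is an explicit case of the archimedean theta correspondence. The differential equations in the proof are dual to that of Vign\'eras \cite{Vi}; see \cite{HT} for the relation between the Weil representation and the wave equation.

Two cases are \emph{exceptional}. If $(d,k)=(1,\frac32)$, then we set $\vartheta_{Q,\phi}:=\sum_{n\in\Z}\phi(n)nq^{Q(n)}$. If $(d,k)=(2,1)$ and $Q$ is anisotropic, then we let $\vartheta_{Q,\phi}$ be the series \eqref{E:Hecketheta}.

\begin{lemma}\label{L:wave}
Let $Q$ have signature $(1,d-1)$, and let $h$ be a cusp form of weight $k\geq1$. In the exceptional cases, assume that $h$ is orthogonal to $\vartheta_{Q,\phi}$. Then $\langle\theta_F,\widetilde h\rangle=0$ for every Schwartz function $F$.
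\end{lemma}

\begin{proof}
The functional $\ell(F):=\langle\theta_F,\widetilde h\rangle$ is a tempered distribution. Consider the elements $\mathsf n:=\sm0100$, $\overline{\mathsf n}:=\sm0010$, and $\mathsf a:=\sm100{-1}$ of the Lie algebra. They act by
\[
\omega(\mathsf n)=2\pi iQ,\qquad\omega(\overline{\mathsf n})=-2\pi i\Box,\qquad\omega(\mathsf a)=\cE+\frac d2.
\]
Here $\Box$ has symbol $Q$, so it is a multiple of the wave operator. Since $h$ is holomorphic of weight $k$, we have
\[
(\mathsf a-2i\mathsf n-k)\widetilde h=0,\qquad(\mathsf n-\overline{\mathsf n}-ik)\widetilde h=0.
\]
Integrating by parts on $\Gamma\backslash G$, we obtain
\[
(\cE+4\pi Q)\ell=\left(k-\frac d2\right)\ell,\qquad2\pi(Q+\Box)\ell=k\ell.
\]
Set $\lambda:=e^{2\pi Q}\ell$. Conjugation by $e^{2\pi Q}$ turns $2\pi(Q+\Box)$ into $2\pi\Box+\cE+\frac d2$. Hence
\begin{equation}\label{E:wave}
\cE\lambda=\left(k-\frac d2\right)\lambda,\qquad\Box\lambda=0.
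\end{equation}

If $d=1$, then $\lambda$ is a polynomial of degree at most $1$ which is homogeneous of degree $k-\frac12$. Thus $\lambda=0$ unless $k=\frac32$, in which case $\lambda=cx$. For $F=xe^{-2\pi Q}$, the function $\theta_F$ is the lift of $\vartheta_{Q,\phi}$. Hence $\ell(F)=0$, and so $c=0$.

Now let $d\geq2$. For $F\in C_c^\infty(\{Q<0\})$ and $R>1$, homogeneity gives
\[
R^{k+\frac d2}\lambda(F)=\ell\left(e^{2\pi Q}F(\,\cdot\,/R)\right).
\]
The right-hand side tends to $0$ as $R\to\infty$, because $\ell$ is tempered. Therefore $\lambda$ is supported in $\{Q\geq0\}$.

Choose real coordinates $(t,y)$ with $Q=t^2-|y|^2$. As a solution of the wave equation, $\lambda$ is a differentiable function of $t$ with values in the distributions in $y$ \cite[Theorem 4.4.8]{Ho}, and it is determined by its Cauchy data at $t=0$. These data are supported at $y=0$. By \eqref{E:wave}, they are homogeneous of degrees $k-\frac d2$ and $k-\frac d2-1$. But a non-zero homogeneous distribution supported at the origin of $\R^{d-1}$ has degree at most $1-d$. Hence $\lambda=0$ unless $k\leq2-\frac d2$.

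Only the case $(d,k)=(2,1)$ remains. Here the Cauchy data are $0$ and a multiple of the Dirac measure, so d'Alembert's formula gives
\[
\ell(F)=c\int_{Q(x)>0}\sgn(x)e^{-2\pi Q(x)}F(x)dx
\]
for a constant $c$. We must show that $c=0$.

Suppose that $Q$ is isotropic, say $Q=zb$ in rational coordinates. Take $F_j:=\rho(zb)\rho(2^jb)$. Then $\ell(F_j)=cc'$, where $c'\neq0$ is independent of $j$. By Lemma \ref{L:Weyl} (3) with $s=3$, we have $\theta_{F_j}(n_ua_v)\ll2^{-2j}Y^{3/2}$. Letting $v\to0$ in Lemma \ref{L:horo} gives $\ell(F_j)\ll2^{-2j}$, and so $c=0$.

Suppose that $Q$ is anisotropic, and let $T$ be as in \eqref{E:Hecketheta}. Choose a smooth even function $\beta_1\geq0$ on $\{Q>0\}$ which is homogeneous of degree $0$, has compact support on $\{Q=1\}$, and satisfies $\sum_{j\in\Z}\beta_1\circ T^j=1$. Let $F:=\sgn\cdot\,\beta_1\rho(Q)$. By \eqref{E:thetaNA} and \eqref{E:frho}, the functions $\theta_F$ and $(\vartheta_{Q,\phi})_\rho$ agree at all points $n_ua_v$. Lemma \ref{L:horo} and \eqref{E:Petersson} then give $\ell(F)=0$, and again $c=0$.
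\end{proof}

\begin{theorem}\label{T:cusp}
Let $f$ be a cusp form of weight $k\geq1$ which is of Hecke type. If $k=1$, then $f$ is a linear combination of Hecke's theta functions. If $k=\frac32$, then it is a linear combination of unary theta functions. If $k\geq2$, then $f=0$.
\end{theorem}

\begin{proof}
By Theorem \ref{T:structure} and \eqref{E:faces}, $f$ is a sum of cone sums of weight at most $k$. Consider the span of the cusp forms $\vartheta_{Q,\phi}$ attached to those cone sums of weight $k$ which fall under an exceptional case. Let $h$ be the component of $f$ orthogonal to this span. By Proposition \ref{P:limit} and Lemma \ref{L:wave}, each of the cone sums contributes $o(1)$ to $v^{k/2}J_v(f,\widetilde h)$. Using \eqref{E:Petersson}, we conclude that
\[
0=\langle f_\rho,\widetilde h\rangle=c_\rho\langle\widetilde f,\widetilde h\rangle=c_\rho\langle\widetilde h,\widetilde h\rangle.
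\]
Thus $h=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
One direction is Proposition \ref{P:sufficient}. Conversely, let $f$ be a modular form of Hecke type. If $k=\frac12$, then the claim is the theorem of Serre and Stark. If $k\in\N$, then we subtract an Eisenstein series and apply Theorem \ref{T:cusp}.

Let $k\in\frac12+\N$. By Theorem \ref{T:structure}, \eqref{E:faces}, and Lemma \ref{L:radial}, the function $t\mapsto\lim_{v\to0}v^kf(t+iv)$ is a linear combination of Gauss sums of signature $(1,2k-1)$. These forms have positive determinant. By Lemma \ref{L:Gauss} with $Q'=Q_0$ and by \eqref{E:Hradial}, there are $\lambda_j$, $a_j$, and $b_j$ such that
\[
h(\tau):=f(\tau)-\sum_j\lambda_j\cH_k(a_j\tau+b_j)
\]
satisfies $v^kh(t+iv)\to0$ for all $t\in\Q$. The series $h$ is of Hecke type. By Theorem \ref{T:cusp}, it therefore suffices to show that $h$ is a cusp form. For $k\geq\frac52$ this is clear, since $h$ is modular and its radial limit at $t$ is a non-zero multiple of its constant term at that cusp.

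For $k=\frac32$, define $\widehat h$ by replacing $\cH_{3/2}$ with $\widehat\cH$. The non-holomorphic part of \eqref{E:Zagier} is $O(v^{-1})$ as $v\to0$, so the radial limits are unchanged. Hence $\widehat h$ tends to $0$ at every cusp. The function $\xi(\widehat h)$ is holomorphic of weight $\frac12$ and bounded at the cusps. As in \cite{BF}, we apply Stokes' theorem to the invariant differential $\widehat h\,\xi(\widehat h)d\tau$. This expresses the Petersson norm of $\xi(\widehat h)$ as a limit of boundary integrals, and these tend to $0$. Thus $\widehat h$ is holomorphic, and so it is a cusp form. Finally, $\widehat h-h$ is holomorphic, has only non-positive Fourier modes, and tends to $0$ as $v\to\infty$. Therefore $h=\widehat h$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:examples}]
(1) The cases $r\leq3$ are Euler's pentagonal number theorem, \eqref{E:Rogers}, and Jacobi's identity. For $r\geq4$, the function $q^{r/24}(q;q)_\infty^r$ is a non-zero cusp form of weight at least $2$.

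(2) For $r=1$ the generating function is a unary theta function, and for $r\in\{2,4\}$ it is an Eisenstein series. For $r=3$ it equals
\[
3\sum_{j=0}^3\cH_{3/2}\left(\frac{\tau+j}4\right)-24\cH_{3/2}(\tau)
\]
by Gauss' theorem. For $r\geq5$ it is the sum of a cusp form and the generating function of the singular series. The latter is of Hecke type by Proposition \ref{P:sufficient}. The cusp form vanishes for $r\leq8$, as is classical, and Rankin \cite{Ra} proved that it is non-zero for every $r>8$. Now apply Theorem \ref{T:cusp}.

(3) There are no non-zero cusp forms of weight $\frac32$ on $\Gamma_0(4)$. Taking traces, we see that $\widehat\cH$ and its translates are orthogonal to all cusp forms. By the proof of Theorem \ref{T:main}, the cuspidal part of a form of weight $\frac32$ of Hecke type is therefore a combination of unary theta functions. For Ramanujan's form, however, the cuspidal part is a non-zero Hecke eigenform whose Shimura lift is the weight $2$ cusp form of level $20$ \cite{OS}.
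\end{proof}

\end{document}
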